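\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[shortlabels]{enumitem}
\setlist{leftmargin=*}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{sample}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\sub}{\subseteq}
\newcommand{\wt}{\widetilde}
\def\cl{\operatorname{cl}}
\def\Lie{\operatorname{Lie}}

\usepackage[colorlinks=true, linkcolor=blue]{hyperref}

\begin{document}

\title[Linear flows on subvarieties of tori]{Linear flows on subvarieties of complex tori and on K\"ahler manifolds}
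\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a topological form of the Ax--Schanuel theorem for analytic subgroups of a compact complex torus: we determine the closure of each irreducible component of the intersection of a subvariety with a coset of such a subgroup. More generally, for any family of holomorphic $1$-forms on a compact K\"ahler manifold, every leaf is dense and equidistributed in a real analytic manifold, and these manifolds come from finitely many maps to real tori.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\pi:\CC^n\to\TT=\CC^n/\Lambda$ be a compact complex torus. Take an analytic subset $Y\sub\TT$, a complex affine subspace $A\sub \CC^n$, and an irreducible component $U$ of $A\cap\pi^{-1}(Y)$. For abelian varieties, Ax's theorem on analytic subgroups \cite[Theorem 1]{ax}, a geometric form of the Ax--Schanuel theorem, computes the dimension of the Zariski closure of $\pi(U)$.

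Ullmo and Yafaev \cite{UY} asked what becomes of Ax's theorems when the Zariski topology is replaced by the Euclidean one. For the Ax--Lindemann theorem, where $Y=\TT$ and $A$ is allowed to be any algebraic variety, the answer was given by Peterzil and Starchenko \cite{PS}. It has since been carried over to nilmanifolds \cite{PS2}, to commutative complex Lie groups \cite{DV} and to compact ball quotients \cite{LM}. All these results reduce to the closure of an orbit of a group.

Once $Y$ is a proper subvariety there is no such orbit. The set $\pi(U)$ is a leaf of a singular holomorphic foliation on a variety which usually has only finitely many automorphisms. Kronecker's theorem says where the coset $\pi(A)$ goes, but it does not say which of its returns to $Y$ belong to the same component. In codimension one, Simpson \cite{simpson} proved that the level sets of the primitive of a holomorphic $1$-form are connected, on a suitable covering, unless the form comes from a curve. For closed subgroups there are the connectedness theorems of Debarre \cite{debarre}. We know of no earlier description of the closure of an arbitrary leaf in higher codimension.

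In this article we show that $\pi(U)$ is as large as its Zariski closure and its linear span allow. There is no assumption of genericity, of non-degeneracy, or of a Diophantine nature. A subset $U$ of a metric space is \emph{relatively dense} if, for some $R$, every point is within distance $R$ of $U$.

\begin{thm}\label{thm:intro1}
Let $U$ be as above and $a\in U$. Let $a+L$ be the complex affine hull of $U$, let $X$ be the Zariski closure of $\pi(U)$, and let $T$ be the real subtorus $\cl(\pi(L))$.
\begin{enumerate}[(i)]
\item $U$ is relatively dense in $a+L$.
\item There is a smooth dense Zariski open set $X^\circ\sub X$ such that $X^\circ\cap(\pi(a)+T)$ is a real analytic manifold with finitely many connected components, and one of these components, $S$, satisfies
\[\cl(\pi(U))=\cl(S).\]
Moreover, $\pi(U)$ is equidistributed in $S$.
\item If $B$ is the smallest complex subtorus with $X\sub\pi(a)+B$, then $\dim U=\dim X+\dim L-\dim B$ and
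\[\dim_\RR S=2\dim X+\dim_\RR T-2\dim B.\]
\end{enumerate}
\end{thm}

The first equality in (iii) is Ax's. Equidistribution is made precise in Theorem~\ref{thm:closure}. The real subtorus and the passage to a component are both necessary (see Section~\ref{sec:examples}).

As in \cite{PS}, finitely many subtori account for all closures. We state this for an arbitrary compact connected K\"ahler manifold $M$, with Albanese map $\alpha:M\to\TT$. Given holomorphic $1$-forms $\omega_1,\dotsc,\omega_k$ on $M$, a \emph{leaf in $M$} is the image of an irreducible component of a fibre of $(\int\omega_1,\dotsc,\int\omega_k)$ on the Albanese covering.

\begin{thm}\label{thm:intro2}
There are finitely many smooth, Zariski locally closed sets $Y_1,\dotsc,Y_l\sub M$ and real subtori $T_1,\dotsc,T_l\sub\TT$ with the following property. The closure of every leaf in $M$ is the closure of a connected component $S$ of a manifold
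\[Y_i\cap\alpha^{-1}(t+T_i),\qquad 1\le i\le l,\quad t\in\TT.\]
The leaf is equidistributed in $S$, and the foliation of $S$ has a unique invariant transverse measure up to a scalar.
\end{thm}

This is the same package of closure, equidistribution and measure rigidity that Ratner's theorems provide for unipotent flows. For simple tori it yields a Bertini theorem with no exceptional members.

\begin{cor}\label{cor:simple}
Assume that $\TT$ is simple. Let $X\sub \TT$ be an irreducible subvariety, and let $L$ be a complex subspace with $\pi(L)$ dense and $\dim X+\dim L>n$. Then for every $c\in\CC^n$, each irreducible component of $\pi^{-1}(X)$ meets $c+L$ in a nonempty irreducible set, and the image of this set is dense in $X$.
\end{cor}

These results are deduced from a statement on the covering space. We fix a holomorphic map $\alpha:M\to\TT$ and a complex subspace $L\sub \CC^n$. Let $\wt M=M\times_\TT\CC^n$, with projection $z:\wt M\to\CC^n$. A \emph{leaf} is an irreducible component of some $z^{-1}(c+L)$. We write $L_0\sub L$ for the span of the tangent directions of the general leaves (see Section~\ref{sec:leaves}).

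\medskip
\noindent{\bf Main Theorem} [see Theorems~\ref{thm:dense} and \ref{thm:closure}]. \emph{There are a proper analytic subset $Z\sub M$ and $R>0$ such that every leaf $U$ that does not lie over $Z$ has the following properties.}
\begin{enumerate}[(i)]
\item \emph{$z(U)$ lies in a coset of $L_0$ and meets every closed ball of radius $R$ centred on that coset.}
\item \emph{Away from $Z$, the image of $U$ in $M$ is dense and equidistributed in a connected component of $\alpha^{-1}(t+T)\setminus Z$, where $T=\cl(\pi(L_0))$ and $t\in\TT$.}
\end{enumerate}

\medskip
The proof has three steps. In Section~\ref{sec:inequality} we consider one-dimensional leaves. A transcendental Morse inequality shows that, at large scales, the tangent directions of every leaf outside $Z$ have almost the same second moments as those of the foliation as a whole. The error is a boundary term involving potentials with logarithmic poles. O-minimality bounds this term uniformly, however close the leaf comes to the poles. In Section~\ref{sec:dense} we combine this with Stokes' theorem and find that the smoothed area measure of a leaf varies too slowly to leave a large hole. This gives (i). In Section~\ref{sec:closure} we use (i) to show that the space of leaves is a finite covering of a real affine space, and (ii) follows from Kronecker's theorem.

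Our theorems do not contain those of \cite{PS}, since $A$ is linear here. The common generalization, with $A$ algebraic and $Y$ arbitrary, is not treated. Neither are non-compact groups.

The use of a Morse inequality against a class of submaximal numerical dimension is modelled on Habegger's use of Siu's inequality in \cite{habegger}. Averaging over a leaf of polynomial growth goes back to Ahlfors and Plante \cite{plante}. Lemma~\ref{lem:ax} is a variant of Ax's argument.

\section{Preliminaries}

\subsection{Leaves}\label{sec:leaves}

Throughout, $M$ is a compact connected K\"ahler manifold, $\alpha:M\to\TT$ is holomorphic, and $L\sub\CC^n$ is a complex subspace. Tangent spaces of $\TT$ are identified with $\CC^n$, and $B(w,s)$ is an open Euclidean ball. Put
\[\wt M=\{(m,w)\in M\times\CC^n:\alpha(m)=\pi(w)\}.\]
The first projection $\rho:\wt M\to M$ is a covering with group $\Lambda$, possibly disconnected. The second projection $z:\wt M\to\CC^n$ is proper. For $W\sub M$ we write $\wt W=\rho^{-1}(W)$. Forms and functions are pulled back to $\wt M$ without change of notation. Let $q:\CC^n\to\CC^n/L$ be the quotient map and let $x=q\circ z$.

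Let $M^\circ$ be the dense Zariski open set on which both $d\alpha$ and $q\circ d\alpha$ have their maximal ranks. On $M^\circ$ the spaces $F_m=d\alpha_m^{-1}(L)$ form a holomorphic subbundle of the tangent bundle. We denote its rank by $r$.

\begin{defn}
A \emph{leaf} is an irreducible component of a fibre of $x$. The \emph{span} of $(\alpha,L)$ is
\[L_0=\sum_{m\in M^\circ}d\alpha(F_m)\sub L.\]
\end{defn}

By the identity principle, $L_0$ is unchanged if $M^\circ$ is replaced by a nonempty open subset.

An \emph{exceptional set} is a proper analytic subset $Z\sub M$ containing $M\setminus M^\circ$. For such a set, $U\mapsto U\setminus\wt Z$ is a bijection from the leaves not contained in $\wt Z$ to the connected components of the fibres of $x$ on $\wt M\setminus\wt Z$. These components are the maximal integral manifolds of $F$ there. Each such leaf has dimension $r$, and $z$ maps it into a coset of $L_0$. Since $F_m=d\alpha_m^{-1}(L_0)$ on $M^\circ$, replacing $L$ by $L_0$ does not change these leaves.

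\subsection{O-minimal preliminaries}

By \emph{definable} we mean definable in $\RR_{\mathrm{an}}$. Thus relatively compact subanalytic subsets of real analytic manifolds are definable. We use three standard properties (see \cite{omin,DM}): the members of a definable family have a bounded number of connected components; the frontier of a nonempty definable set has smaller dimension than the set; and the dimension formula holds for the fibres of a definable map.

\begin{lem}\label{lem:area}
Let $K\sub\wt M$ be open, relatively compact and definable, and let $\phi:K\to\RR^{2r}$ be bounded, real analytic and definable. There is a constant $C$ such that
\[\int_{U\cap K}|d\phi_1\wedge\dots\wedge d\phi_{2r}|\le C\]
for every leaf $U$ meeting $\wt{M^\circ}$. In particular, the K\"ahler volume of $U\cap z^{-1}(B(w,1))$ is bounded independently of such $U$ and of $w\in\CC^n$.
\end{lem}
\begin{proof}
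Let $e$ be the value of $x$ on $U$. By the area formula, the integral equals $\int N(b)\,db$, where $N(b)$ counts the points of $U\cap K\cap \wt{M^\circ}$ at which $\phi=b$ and $\phi|_U$ is a local diffeomorphism. Each of these is an isolated point of
\[\{y\in K\cap\wt{M^\circ}: x(y)=e,\ \phi(y)=b\}.\]
These sets form a definable family, so $N(b)$ is bounded uniformly in $e$ and $b$. Also $N$ vanishes outside the bounded set $\phi(K)$.

For the last statement we translate by $\Lambda$ so that $w$ lies in a fixed compact set. We then cover the relevant part of $\wt M$ by finitely many charts, and take for $\phi$ each $2r$-tuple of real coordinates.
\end{proof}

\subsection{Basics on subtori}

\begin{fact}\label{fact:subtorus}
Let $X\sub\TT$ be an irreducible analytic set whose tangent spaces at general points lie in a complex subspace $W$. Then $X$ lies in a coset of a complex subtorus $B$ with $\Lie B\sub W$.
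\end{fact}

Indeed, the sums $(X-X)+\dots+(X-X)$ form an increasing chain of irreducible analytic sets, which stabilizes at a subtorus $B$. By Sard's theorem, $\Lie B$ is a sum of tangent spaces of $X$ at general points.

\begin{fact}[Kronecker, Weyl]\label{fact:weyl}
Let $\ft$ be a real vector space, $\Lambda_T$ a lattice in $\ft$, and $L\sub\ft$ a subspace with $L+\Lambda_T$ dense. Let $\Lambda'\le\Lambda_T$ have finite index. Then $L+\Lambda'$ is dense. If $G$ is a bounded, $\Lambda'$-periodic and almost everywhere continuous function on $\ft$, then its averages over expanding concentric balls in any coset of $L$ converge to its mean on $\ft/\Lambda'$.
\end{fact}

\subsection{Facts from complex geometry}

A \emph{K\"ahler resolution} of an irreducible compact analytic space is a bimeromorphic holomorphic map onto it from a compact K\"ahler manifold. Irreducible analytic subsets and holomorphic images of compact K\"ahler manifolds have K\"ahler resolutions, by Hironaka's theorem and \cite{varouchas}.

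\begin{fact}\label{fact:morse}
Let $\dim M=N+1$, and let $a,b$ be K\"ahler classes on $M$ with
\[a^{N+1}-(N+1)\,a^N b>0.\]
Then there are a K\"ahler resolution $\sigma:M'\to M$, a K\"ahler form $\kappa'$ on $M'$, finitely many prime divisors $D_j\sub M'$ and real numbers $\lambda_j>0$ such that
\[\sigma^*(a-b)=\{\kappa'\}+\sum_j\lambda_j\{D_j\}.\]
\end{fact}

By Popovici's theorem \cite[Theorem 1.1]{popovici}, the class $a-b$ contains a K\"ahler current. The displayed decomposition of such a class comes from Demailly's regularization theorem; see \cite[Section 3]{DP}.

\begin{fact}[{Bishop; see \cite[\S\S15--16]{chirka}}]\label{fact:bishop}
Let $U_j$ be analytic subsets of a complex manifold, of pure dimension $r$ and with locally uniformly bounded volumes. After passing to a subsequence, the currents $[U_j]$ converge to a locally finite sum $\sum n_i[V_i]$, with $n_i$ positive integers and $V_i$ irreducible of dimension $r$. Along this subsequence the sets $U_j$ converge to $\bigcup V_i$.
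\end{fact}

We also use Lelong's inequality: an analytic curve in $\CC^n$ through $w$ has area at least that of the unit disc in $B(w,1)$. We normalize $d^c$ so that $dd^c\log|g|=[\operatorname{div} g]$ for holomorphic $g$.

\section{An inequality on one-dimensional leaves}\label{sec:inequality}

In this section $r=1$ and $L=L_0\ne0$. Since $\ker d\alpha_m\sub F_m$ and $L_0\neq 0$, the map $d\alpha$ is injective on $M^\circ$.

Write $\dim M=N+1$. Let $\kappa=\frac i2\sum dz_j\wedge d\bar z_j$ be the Euclidean form on $\CC^n$. Let $\omega$ be the form on $M$ obtained by pulling back a Euclidean form on $\CC^n/L$. It is smooth, closed and semipositive, and its kernel on $M^\circ$ is $F$. Hence $\omega^{N+1}=0$, and $\omega$ vanishes on every leaf.

For a $(1,1)$-form $\beta$ with constant coefficients on $\CC^n$ put
\[I(\beta)=\int_M\alpha^*\beta\wedge\omega^N\Big/\int_M\alpha^*\kappa\wedge\omega^N .\]
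For $m\in M^\circ$ let $v_m$ be a unit vector spanning $d\alpha(F_m)$. At $m$ we have
\[\alpha^*\beta\wedge\omega^N=\beta(v_m,iv_m)\,\alpha^*\kappa\wedge\omega^N,\]
and $\alpha^*\kappa\wedge\omega^N$ is a positive volume form. Thus $I(\beta)$ is the mean of $\beta(v_m,iv_m)$ for a probability measure of full support on $M^\circ$.

The next proposition says that the sign of this mean controls every leaf outside an exceptional set.

\begin{prop}\label{prop:key}
Let $\beta$ be a real constant $(1,1)$-form with $I(\beta)>0$. There are an exceptional set $Z$ and a constant $C$ with the following property. Let $U\not\sub\wt Z$ be a leaf, let $0<\delta\le1$, and let $h>0$ be a smooth function on $\CC^n$ with $|\nabla h|\le4\delta h$ and $h=O(e^{-\delta|z|})$. Then
\[\int_U h\,\beta\ \ge\ -C\delta\int_U h\,\kappa .\]
\end{prop}
\begin{proof}
Both integrals converge, by Lemma~\ref{lem:area}.

Choose a K\"ahler form $\kappa_1$ on $M$ such that $\alpha^*\beta+\kappa_1$ is K\"ahler. For $t>0$ put $a=\{\alpha^*\beta+\kappa_1+t\omega\}$ and $b=\{\kappa_1\}$. Since $\omega^{N+1}=0$,
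\[a^{N+1}-(N+1)a^Nb=(N+1)\,t^N\int_M\alpha^*\beta\wedge\omega^N+O(t^{N-1}).\]
This is positive for large $t$. We fix such a $t$ and apply Fact~\ref{fact:morse}.

Let $s_j$ be the canonical section of $\mathcal O(D_j)$, and choose a smooth Hermitian metric on this bundle. By the $dd^c$-lemma and the Poincar\'e--Lelong formula, there is a smooth function $u$ on $M'$ such that
\begin{equation}\label{eq:potential}
\sigma^*(\alpha^*\beta+t\omega)=\kappa'+\sum_j\lambda_j[D_j]+dd^c\psi,
\qquad \psi=u-\sum_j\lambda_j\log\|s_j\|.
\end{equation}
Let $Z$ be an exceptional set which contains every $\sigma(D_j)$ and outside which $\sigma$ is an isomorphism. Let $U\not\sub\wt Z$ be a leaf. Its strict transform $U'$ is a leaf of $(\alpha\circ\sigma,L)$ on which no $s_j$ vanishes identically. As $\omega$ vanishes on $U'$, equation \eqref{eq:potential} gives
\begin{equation}\label{eq:sub}
\beta\ge dd^c\psi
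\end{equation}
in the sense of currents on the normalization of $U'$.

The function $\psi$ is unbounded, and we have no control over the distance from $U'$ to its poles. However, its gradient is uniformly integrable.

\begin{claim}\label{claim:flux}
There is a constant $C_1$, independent of $U$, such that
\[\int_{U'\cap z^{-1}(Q)}|d\ell\wedge d^c\psi|\le C_1\]
for every unit cube $Q\sub\CC^n$ and every real coordinate $\ell$ on $\CC^n$.
\end{claim}
\begin{proof}[Proof of the claim]
The forms $d\ell$ and $d^c\psi$ are $\Lambda$-invariant, and $\Lambda$ permutes the leaves. So we may assume that $Q$ lies in a fixed compact set. Cover the preimage of this set in $\wt{M'}$ by finitely many coordinate balls $K$, such that each $s_j$ is given by a holomorphic function $g_j$ near $\cl(K)$. On $K$, the form $d^c\psi$ is the sum of a bounded smooth form and a constant linear combination of the forms $d\arg g_j$.

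The contribution of the smooth form is bounded by a constant times the volume of $U'\cap K$. This volume is bounded by Lemma~\ref{lem:area}, applied to $M'$.

For $d\arg g_j$ we apply the same lemma to $\phi=(\ell,\arg g_j)$ on the open set $\{y\in K:g_j(y)\notin(-\infty,0]\}$, where $\arg$ takes values in $(-\pi,\pi)$. This map is bounded, analytic and definable. On each branch of $U'\cap K$, either the omitted set has measure zero, or $g_j$ is constant and $d\arg g_j=0$. The claim follows.
\end{proof}

Tile $\CC^n$ by unit cubes, and let $\mathcal Q$ be the set of cubes meeting $z(U)$. Multiply \eqref{eq:sub} by $h$ and integrate by parts. By the claim,
\[\int_U h\,\beta\ \ge\ -\int_{U'}dh\wedge d^c\psi\ \ge\ -2nC_1\sum_{Q\in\mathcal Q}\sup_Q|\nabla h|.\]
To justify the integration by parts, replace $h$ by $h\,\chi(z/s)$, with $\chi$ a cutoff function, and let $s\to\infty$. The extra term is $O\big(s^{-1}\sum_Q\sup_Qh\big)$, again by the claim.

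Since $z$ is proper and is not constant on $U$, the set $z(U)$ is an analytic curve in $\CC^n$. For each $Q\in\mathcal Q$ choose a unit ball centred at a point of $z(U)\cap Q$. These balls have bounded overlap, and $z(U)$ has area bounded below in each of them. As $|\nabla\log h|\le4$, the function $h$ varies by a bounded factor on the union of $Q$ and its ball. Therefore
\[\sum_{Q\in\mathcal Q}\sup_Q|\nabla h|\le4\delta\sum_{Q\in\mathcal Q}\sup_Q h\le C_2\,\delta\int_Uh\,\kappa,\]
with $C_2$ depending only on $n$. This proves the proposition.
\end{proof}

\section{Leaves are relatively dense}\label{sec:dense}

We return to an arbitrary pair $(\alpha,L)$. The goal of this section is the first half of the Main Theorem.

\begin{thm}\label{thm:dense}
There are an exceptional set $Z$ and $R>0$ such that, for every leaf $U\not\sub\wt Z$, each point of the coset of $L_0$ containing $z(U)$ is within distance $R$ of $z(U)$.
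\end{thm}

There is nothing to prove if $L_0=0$. We therefore assume that $L=L_0\neq0$, and put $d=\dim L$.

\subsection{Leaves of dimension one}

Assume that $r=1$. Choose unitary coordinates in which $L=\{z_{d+1}=\dots=z_n=0\}$. For $j,k\le d$ put
\[a_{jk}=I\big(\tfrac i2dz_j\wedge d\bar z_k\big),\qquad
\gamma_{jk}=\tfrac i2dz_j\wedge d\bar z_k-a_{jk}\,\kappa .\]
The number $a_{jk}$ is the mean of $(v_m)_j\overline{(v_m)_k}$. Since the vectors $v_m$ span $L$, the Hermitian matrix $(a_{jk})$ is positive definite. Let $\Gamma$ be the finite set of real and imaginary parts of the forms $\gamma_{jk}$. Every $\gamma\in\Gamma$ is a real $(1,1)$-form with $I(\gamma)=0$.

Let $\varepsilon>0$, to be chosen below. Apply Proposition~\ref{prop:key} to the finitely many forms $\varepsilon\kappa\pm\gamma$ with $\gamma\in\Gamma$. We obtain an exceptional set $Z$ and a constant $C_\varepsilon$ such that
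\begin{equation}\label{eq:twosided}
\Big|\int_Uh\,\gamma\Big|\le(\varepsilon+C_\varepsilon\delta)\int_Uh\,\kappa
\qquad(\gamma\in\Gamma)
\end{equation}
for all $U$, $\delta$ and $h$ as in that proposition.

Fix a leaf $U\not\sub\wt Z$, with $z(U)\sub c+L$. For $p\in c+L$ and $0<\delta\le 1$ define
\[f_p(z)=\exp\Big(-\sqrt{1+\delta^2|z-p|^2}\Big),\qquad \Phi(p)=\int_Uf_p\,\kappa .\]
Then $|\nabla f_p|\le\delta f_p$ and $\|\nabla^2f_p\|\le2\delta^2f_p$. By Lemma~\ref{lem:area}, $\Phi$ is finite and may be differentiated under the integral sign.

\begin{lem}\label{lem:gradient}
There are $\varepsilon$ and $\delta$, independent of $U$, for which $|\nabla\Phi|\le\frac\delta4\Phi$ on $c+L$.
\end{lem}
\begin{proof}
Write $f=f_p$. For a real unit vector $u$ let $g=\delta^{-1}\partial_uf$. Then $|g|\le f$ and $|\nabla g|\le2\delta f$. The functions $h_\pm=2f\pm g$ satisfy $f\le h_\pm\le3f$ and $|\nabla h_\pm|\le4\delta h_\pm$, so \eqref{eq:twosided} applies to them. Since $h_+-h_-=2g$ and $h_++h_-=4f$, we get
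\begin{equation}\label{eq:signed}
\Big|\int_U(\partial_uf)\,\gamma\Big|\le2\delta(\varepsilon+C_\varepsilon\delta)\,\Phi(p)
\qquad(\gamma\in\Gamma).
\end{equation}

Now apply Stokes' theorem on $U$ to the exponentially decaying form $\frac i2f\,d\bar z_k$, for $k\le d$. On $U$ the forms $dz_j$ with $j>d$ vanish, as do all forms of type $(0,2)$. Hence
\[0=\sum_{j\le d}\int_U\frac{\partial f}{\partial z_j}\,\tfrac i2dz_j\wedge d\bar z_k
=-\sum_{j\le d}a_{jk}\frac{\partial\Phi}{\partial p_j}
+\sum_{j\le d}\int_U\frac{\partial f}{\partial z_j}\,\gamma_{jk}.\]
The last sum is controlled by \eqref{eq:signed}, and $(a_{jk})$ is invertible. As $\Phi$ is real, it follows that
\[|\nabla\Phi|\le C_0\,\delta(\varepsilon+C_\varepsilon\delta)\,\Phi,\]
where $C_0$ depends only on the matrix $(a_{jk})$. We choose first $\varepsilon$ and then $\delta$ so that $C_0(\varepsilon+C_\varepsilon\delta)\le\frac14$.
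\end{proof}

Fix these values of $\varepsilon$ and $\delta$. Let $p'\in c+L$ be at distance $s$ from $z(U)$, and let $p\in z(U)$ be a nearest point. By Lelong's inequality, $\Phi(p)\ge c_1$ for an absolute constant $c_1>0$. Lemma~\ref{lem:gradient} then gives
\[\Phi(p')\ge c_1e^{-\delta s/4}.\]
On the other hand $|z-p'|\ge s$ on $U$, so
\[\Phi(p')\le e^{-\delta s/2}\int_Ue^{-\delta|z-p'|/2}\,\kappa\le C_3\,e^{-\delta s/2}.\]
By Lemma~\ref{lem:area}, $C_3$ is independent of $U$ and $p'$. Hence $s\le\frac4\delta\log(C_3/c_1)$. This proves Theorem~\ref{thm:dense} when $r=1$.

\subsection{Generically finite maps}

Assume next that $d\alpha$ is injective on $M^\circ$. Choose points $m_1,\dotsc,m_d\in M^\circ$ and a basis $v_1,\dotsc,v_d$ of $L$ with $v_i\in d\alpha(F_{m_i})$. For each $i$ choose a subspace $L^i\sub L$ of codimension $r-1$ such that
\[L^i\cap d\alpha(F_{m_i})=\CC v_i .\]
The space $d\alpha_m^{-1}(L^i)$ has dimension at least one for all $m\in M^\circ$, and exactly one at $m_i$. So the general leaves of $(\alpha,L^i)$ have dimension one, and the span $L_0^i$ of this pair contains $v_i$. Let $Z_i$ and $R_i$ be given by the case already proved. Put
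\[Z=(M\setminus M^\circ)\cup\bigcup_iZ_i,\qquad R=\sum_i(R_i+1).\]

Let $U\not\sub\wt Z$ be a leaf of $(\alpha,L)$, let $y_0\in U\setminus\wt Z$, and let $w=w_1+\dots+w_d\in L$ with $w_i\in \CC v_i$. We construct points $y_i\in U\setminus\wt Z$ inductively. The leaf of $(\alpha,L^i)$ through $y_{i-1}$ is irreducible and lies in $U$ near $y_{i-1}$, so it lies in $U$. It is not contained in $\wt Z$, so its points outside $\wt Z$ are dense in it. Hence it contains a point $y_i\notin\wt Z$ with
\[|z(y_i)-z(y_{i-1})-w_i|\le R_i+1.\]
Then $|z(y_d)-z(y_0)-w|\le R$, as required.

\subsection{The general case}

Let $g:M\to M_1$ be the Stein factorization of $\alpha$, and let $M_2\to M_1$ be a K\"ahler resolution. The induced map $\alpha_2:M_2\to\TT$ is generically finite. Over the locus where $M_2\to M_1$ is an isomorphism and $g$ is a submersion, $F$ is the pullback of the corresponding bundle on $M_2$. So $(\alpha_2,L)$ has span $L_0$. Let $Z_2$ and $R$ be given by the previous case for $(\alpha_2,L)$.

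Choose a dense Zariski open set $W\sub M_1$, identified with an open subset of $M_2\setminus Z_2$, over which $g$ is a submersion. Let $Z$ be an exceptional set in $M$ containing $M\setminus g^{-1}(W)$.

Take a leaf $U$ and a point $y\in U\setminus\wt Z$, and let $U_2$ be the leaf of $(\alpha_2,L)$ through the image of $y$. The manifold $U_2\cap\wt W$ is connected and dense in $U_2$. Since $g$ is proper with connected fibres, the preimage of $U_2\cap\wt W$ in $\wt M$ is a connected manifold. It is open in a fibre of $x$ and contains $y$, so it lies in $U$. Thus the closed set $z(U)$ contains $z(U_2)$. This ends the proof of Theorem~\ref{thm:dense}.\qed

\section{Describing the closure of a leaf}\label{sec:closure}

We replace $L$ by $L_0$ and keep $Z$ and $R$ from Theorem~\ref{thm:dense}. Any larger exceptional set would do equally well. In this section ``leaf'' means a leaf not contained in $\wt Z$. Let
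\[T=\cl(\pi(L)),\qquad\ft=\Lie T\sub\CC^n,\qquad\Lambda_T=\Lambda\cap\ft.\]
Fix $c\in\CC^n$ and put
\[\CS=z^{-1}(c+\ft)\setminus\wt Z,\qquad E=q(c+\ft).\]
Thus $E$ is a real affine space, on which $\Lambda_T$ acts by translations with dense orbits. Also
\[\CS/\Lambda_T=\rho(\CS)=\alpha^{-1}(\pi(c)+T)\setminus Z .\]
To measure volumes we fix a smooth semipositive $(1,1)$-form $\eta$ on $M$ that is positive on $M\setminus Z$.

\begin{thm}\label{thm:closure}
The sets $\CS$ and $\rho(\CS)$ are real analytic manifolds with finitely many connected components, and $x:\CS\to E$ is a submersion. Let $\CS_0$ be a component of $\CS$ and let $S=\rho(\CS_0)$.
\begin{enumerate}[(i)]
\item For every $e\in E$, the set $\CS_0\cap x^{-1}(e)$ equals $U\setminus\wt Z$ for a single leaf $U$.
\item $S$ is a component of $\rho(\CS)$, and $\rho(U\setminus\wt Z)$ is dense in $S$ for each such $U$.
\item Up to a scalar, the only locally finite holonomy invariant transverse measure on $S$ is the one induced by Lebesgue measure on $E$.
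\item The product of this transverse measure with the volume $\eta^r$ on the leaves has finite mass. Let $\nu$ be its normalization to a probability measure on $S$. For $U$ as in (i) and $w\in z(U)$, put $U(s)=U\cap z^{-1}(B(w,s))$. Then for every continuous function $g$ on $M$,
\[\lim_{s\to\infty}\ \int_{U(s)}g\,\eta^r\Big/\int_{U(s)}\eta^r=\int_Sg\,d\nu .\]
\end{enumerate}
\end{thm}

If $L=0$, then $E$ is a point and the leaves are compact, so the theorem is clear. We assume that $L\neq0$ and $\CS\ne\emptyset$.

\subsection{Transversality}

\begin{lem}\label{lem:ax}
Let $U$ be a leaf and let $m\in\rho(U)\setminus Z$. Put $W=d\alpha(T_mM)+L$. Let $M_U$ be the Zariski closure of $\rho(U)$ in $M$, and let $B$ be the smallest complex subtorus with a coset containing $\alpha(M_U)$. Then
\[\ft\sub\Lie B\sub W.\]
\end{lem}
\begin{proof}
On $\wt M\setminus\wt Z$ the map $x$ has constant rank. Locally it is therefore a submersion onto a submanifold of $\CC^n/L$, and the image of $dx$ is the tangent space of that submanifold. So the image of $dx$ is locally constant along the fibres of $x$, and hence constant on the connected set $U\setminus\wt Z$.

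It follows that the analytic set $\{m'\in M:d\alpha(T_{m'}M)\sub W\}$ contains $\rho(U)$. It therefore contains the irreducible set $M_U$. Fact~\ref{fact:subtorus}, applied to $\alpha(M_U)$, gives $\Lie B\sub W$.

The connected set $z(U)$ lies in a coset of $\Lie B$, and it is relatively dense in a coset of $L$. Hence $L\sub\Lie B$. Since $B$ is closed, $T\sub B$.
\end{proof}

By the lemma, $d\alpha(T_mM)+\ft=d\alpha(T_mM)+L$ for all $m\notin Z$. So the composition of $z$ with $\CC^n\to\CC^n/\ft$ has constant rank on $\wt M\setminus\wt Z$. Its fibre $\CS$ is thus a real analytic manifold, with tangent spaces $dz^{-1}(\ft)$. Every vector of $\ft$ is congruent modulo $L$ to one of the form $dz(v)$, and then $dz(v)\in\ft$. Hence $x:\CS\to E$ is a submersion, and
\begin{equation}\label{eq:dim}
\dim_\RR\CS=2r+\dim_\RR E.
\end{equation}
The connected components of its fibres are the sets $U\setminus\wt Z$, for $U$ a leaf over a point of $E$. The quotient $\rho(\CS)$ is a manifold as well.

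\subsection{Limits of leaves}

The map $x:\CS\to E$ is not proper, and a sequence of leaves could in principle disappear into $\wt Z$. We now rule this out.

Let $\partial\CS=\cl(\CS)\setminus\CS=\cl(\CS)\cap\wt Z$. Call a point $w\in c+\ft$ \emph{good} if
\[\dim_\RR\Big(\partial\CS\cap z^{-1}\big((w+L)\cap B(w,R+2)\big)\Big)<2r .\]
This condition is invariant under $\Lambda_T$.

\begin{lem}\label{lem:good}
Almost every point of $c+\ft$ is good, and every coset of $L$ in $c+\ft$ contains a good point.
\end{lem}
\begin{proof}
As $w$ ranges over a bounded set, only a relatively compact definable part of $\partial\CS$ is involved. By \eqref{eq:dim} this part has dimension less than $2r+\dim_\RR E$. So the points of $E$ over which its fibre has dimension at least $2r$ form a definable set of dimension less than $\dim_\RR E$.

Hence the points that are not good lie in a closed, $\Lambda_T$-invariant set of measure zero. The complement of that set is nonempty, open and $\Lambda_T$-invariant. It meets every coset of $L$ because $L+\Lambda_T$ is dense in $\ft$.
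\end{proof}

\begin{lem}\label{lem:limit}
Let $w_j\to w$ in $c+\ft$, with $w$ good, and let $U_j$ be a leaf over $q(w_j)$. After passing to a subsequence, $[U_j]$ converges to a sum $\sum n_i[V_i]$ as in Fact~\ref{fact:bishop}. At least one $V_i$ meets $z^{-1}(B(w,R+2))$, and no $V_i$ that meets this set is contained in $\wt Z$.
\end{lem}
\begin{proof}
The volumes are locally bounded by Lemma~\ref{lem:area}, so Fact~\ref{fact:bishop} applies. By Theorem~\ref{thm:dense}, each $U_j$ has a point $y_j$ with $|z(y_j)-w_j|\le R$. Since $z$ is proper, these points accumulate, which gives the first assertion.

Each $U_j$ lies in $\cl(\CS)$, so each $V_i$ lies in $\cl(\CS)\cap z^{-1}(w+L)$. If $V_i\sub\wt Z$, then $V_i\sub\partial\CS$. As $V_i$ has real dimension $2r$ at each of its points and $w$ is good, such a $V_i$ cannot meet $z^{-1}(B(w,R+2))$.
\end{proof}

\subsection{Proof of Clauses (i), (ii) and (iii)}

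For $e\in E$ let $\mu(e)$ be the number of leaves over $e$. By Theorem~\ref{thm:dense} all of them meet one compact subset of $\wt M$. They are irreducible components of an analytic set, so $\mu(e)$ is finite.

Fix $e$. Choose local sections $\tau_1,\dotsc,\tau_{\mu(e)}$ of $x:\CS\to E$ on a ball $D$ around $e$, such that the points $\tau_i(e)$ lie on the different leaves over $e$. Let $\Omega_i\sub\CS$ be the union of the components of fibres that meet $\tau_i(D)$. Since $x$ is a submersion, $\Omega_i$ is open.

\begin{claim}\label{claim:sections}
If $e'$ is close enough to $e$, then every leaf over $e'$ passes through one of the points $\tau_i(e')$.
\end{claim}
\begin{proof}[Proof of the claim]
Otherwise there are $e_j\to e$ and leaves $U_j$ over $e_j$ that are disjoint from all the sets $\Omega_i$. By Lemma~\ref{lem:good} there is a good point $w$ with $q(w)=e$. Choose $w_j\to w$ with $q(w_j)=e_j$. By Lemma~\ref{lem:limit}, along a subsequence, some points $y_j\in U_j$ converge to a point $y\in\CS$ over $e$. This point lies in some $\Omega_i$. Hence so does $y_j$ for large $j$, a contradiction.
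\end{proof}

Thus $\mu\le\mu(e)$ near $e$. The function $\mu$ is invariant under $\Lambda_T$, whose orbits in $E$ are dense. So $\mu\le\mu(e)$ everywhere. As $e$ was arbitrary, $\mu$ is constant.

It follows that for $e'$ near $e$ the points $\tau_i(e')$ lie on distinct leaves and account for all the leaves over $e'$. In other words, the space of leaves of $\CS$ is a finite covering of $E$. This covering is trivial, since $E$ is an affine space. The map from $\CS$ to its space of leaves is open with connected fibres. Therefore $\CS$ has $\mu$ connected components, and each contains exactly one component of each fibre of $x$. This proves (i), and it also shows that $\rho(\CS)$ has finitely many components.

The group $\Lambda_T$ permutes the components of $\CS$. So the stabilizer $\Lambda'$ of $\CS_0$ has finite index, and $S=\CS_0/\Lambda'$ is a component of $\CS/\Lambda_T$. Let $U$ be the leaf meeting $\CS_0$ over $e$. By (i), the union of the $\Lambda'$-translates of $U\setminus\wt Z$ is
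\[\CS_0\cap x^{-1}\big(e+q(\Lambda')\big).\]
The set $e+q(\Lambda')$ is dense in $E$ by Fact~\ref{fact:weyl}, and $x$ is open on $\CS_0$. Hence this union is dense in $\CS_0$, which proves (ii).

An invariant transverse measure on $S$ lifts to one on $\CS_0$. The fibres of the surjective submersion $x:\CS_0\to E$ are connected, so the lift comes from a Radon measure on $E$. That measure is invariant under the dense group of translations $q(\Lambda')$. It is therefore a multiple of Lebesgue measure, which proves (iii).

\subsection{Proof of Clause (iv)}

Let $\chi\ge0$ be a continuous function on $\CC^n$, supported in $B(0,1)$, with $\int_L\chi=1$. For $w\in c+\ft$ let $U_w$ be the leaf meeting $\CS_0$ over $q(w)$, and put
\[G(w)=\int_{U_w}\chi(z-w)\,g\,\eta^r .\]
This function is $\Lambda'$-periodic, and it is bounded by Lemma~\ref{lem:area}.

We claim that $G$ is continuous at each good point $w$. Let $w_j\to w$. On $\wt M\setminus\wt Z$ the currents $[U_{w_j}]$ converge to $[U_w]$, because there they are the fibres of a submersion on the closed submanifold $\CS_0$. By Lemma~\ref{lem:limit}, no limit of a subsequence has mass on $\wt Z\cap z^{-1}(B(w,R+2))$. So $[U_{w_j}]\to[U_w]$ on $z^{-1}(B(w,R+2))$, and $G(w_j)\to G(w)$.

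By Lemma~\ref{lem:good}, Fact~\ref{fact:weyl} now applies to $G$. Let $\nu_0$ be the product on $S$ of $\eta^r$ and Lebesgue measure on $E$. By Fubini's theorem and $\int_L\chi=1$, the mean of $G$ over $(c+\ft)/\Lambda'$ is
\[c_2\int_Sg\,d\nu_0,\]
where $c_2>0$ does not depend on $g$. Taking $g=1$ shows that $\nu_0$ has finite mass, and this mass is clearly positive.

Finally let $w\in z(U)$ and $d=\dim L$. Then $U_{w+l}=U$ for all $l\in L$, and Fubini's theorem gives
\[\int_{l\in L,\ |l|<s}G(w+l)\,dl=\int_{U(s)}g\,\eta^r+O(s^{2d-1}).\]
The error comes from the part of $U$ over the shell $s-1\le|z-w|\le s+1$ in $w+L$. This shell is covered by $O(s^{2d-1})$ unit balls, to which Lemma~\ref{lem:area} applies. Hence
\[s^{-2d}\int_{U(s)}g\,\eta^r\longrightarrow c_3\int_Sg\,d\nu_0,\]
with $c_3>0$ independent of $g$. Dividing by the same limit for $g=1$ proves (iv), and with it Theorem~\ref{thm:closure}.\qed

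\section{Completing the proofs}

\subsection{Proof of Theorem~\ref{thm:intro1}}

The set $X$ is irreducible, and
\[U\sub(a+L)\cap\pi^{-1}(X)\sub A\cap\pi^{-1}(Y).\]
So $U$ is also an irreducible component of the middle set. Let $\alpha:M\to X$ be a K\"ahler resolution. Since $\pi(U)$ is Zariski dense in $X$, the strict transform $U'$ of $U$ is a leaf of $(\alpha,L)$, and $\rho(U')$ is Zariski dense in $M$. In particular $U'$ lies over no exceptional set.

We have $U=z(U')\sub a+L_0$, so $L_0=L$ by the choice of $L$. Clause (i) is now Theorem~\ref{thm:dense}.

Enlarge $Z$ so that $\alpha$ maps $M\setminus Z$ isomorphically onto a Zariski open set $X^\circ\sub X$. Clause (ii) follows from Theorem~\ref{thm:closure} with $\eta=\alpha^*\kappa$, since $U'\setminus\wt Z$ is dense in $U'$.

For (iii), Lemma~\ref{lem:ax} gives $L\sub\Lie B\sub d\alpha(T_mM)+L$ at a point $m\in\rho(U')\setminus Z$. Also $d\alpha(T_mM)\sub\Lie B$. So $d\alpha(T_mM)+L=\Lie B$, and $x$ has rank $\dim B-\dim L$. This is the formula for $\dim U$. The formula for $\dim_\RR S$ follows from \eqref{eq:dim}.\qed

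\subsection{Proof of Theorem~\ref{thm:intro2}}

The forms $\omega_j$ are pulled back from linear forms on $\CC^n$. Let $L$ be their common kernel. The leaves in $M$ are then the sets $\rho(U)$, for $U$ a leaf of $(\alpha,L)$.

We construct a finite list of irreducible subvarieties of $M$, starting with $M$ itself. For a member $V$ of the list, take a K\"ahler resolution $M_V\to V$ and apply Theorem~\ref{thm:closure} to $M_V\to\TT$ and $L$. This gives a real subtorus $T_V$ and an exceptional set. We enlarge the latter so that its complement maps isomorphically onto a Zariski open set $V^\circ\sub V$. We then add the irreducible components of $V\setminus V^\circ$ to the list. Dimensions drop, so the process stops. The pairs $(Y_i,T_i)$ are the pairs $(V^\circ,T_V)$.

Let $U$ be a leaf, and let $V$ be a minimal member of the list containing $\rho(U)$. Since $U$ is irreducible, $\rho(U)$ meets $V^\circ$. The strict transform of $U$ is therefore a leaf over $M_V$ that does not lie over the exceptional set. Theorem~\ref{thm:closure} applies to it, with $\eta$ the pullback of a K\"ahler form on $M$.\qed

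\subsection{Proof of Corollary~\ref{cor:simple}}\label{sec:simple}

Let $U$ be any irreducible component of any set $(c+L)\cap\pi^{-1}(X)$. Then
\[\dim U\ge\dim X+\dim L-n>0.\]
Let $X'\sub X$ be the Zariski closure of $\pi(U)$, and let $L'\sub L$ be the direction of the affine hull of $U$. As $\TT$ is simple, Theorem~\ref{thm:intro1}(iii) gives
\[\dim X'=\dim U+n-\dim L'\ge\dim X+\dim L-\dim L'.\]
Hence $X'=X$ and $L'=L$. So far we have not used the density of $\pi(L)$.

Let $\alpha:M\to X$ be a K\"ahler resolution. A component $U$ as above exists for some $c$, so $L_0=L$, and therefore $T=\TT$. In Theorem~\ref{thm:closure} we then have $E=\CC^n/L$ and $\CS=\wt M\setminus\wt Z$. The connected components of $\CS$ correspond to the irreducible components of $\pi^{-1}(X)$.

Let $X_1$ be one of these irreducible components. Every component of $X_1\cap(c+L)$ has dimension at least $\dim X+\dim L-n$. By the first paragraph and Theorem~\ref{thm:intro1}(iii), this is the dimension of every component of $\pi^{-1}(X)\cap(c+L)$. So each component of $X_1\cap(c+L)$ is one of the latter, and has Zariski dense image in $X$. By Theorem~\ref{thm:closure}(i) there is exactly one such component. By Theorem~\ref{thm:closure}(ii) its image is dense in $X$.\qed

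\section{Examples}\label{sec:examples}

The first two examples show that the form of Theorem~\ref{thm:intro1}(ii) cannot be simplified.

\begin{sample}
Let $\TT$ be a simple abelian threefold and let $X\sub\TT$ be a smooth ample surface. Let $\chi:\TT\to S^1$ be a surjective character with connected kernel $T$, and put $L=\ft\cap i\ft$. Then $\dim L=2$. The closure of $\pi(L)$ is contained in $T$. It cannot have real dimension $4$, as it would then be a complex subtorus. So it equals $T$.

By the first paragraph of Section~\ref{sec:simple}, every component $U$ of $(c+L)\cap\pi^{-1}(X)$ has Zariski dense image in $X$ and affine hull $c+L$. By Theorem~\ref{thm:intro1}, $\cl(\pi(U))$ has real dimension $3$. Thus no leaf is algebraic and no leaf is dense.
\end{sample}

\begin{sample}
Keep this notation, and choose $X$ so that it is not invariant under any nonzero $2$-torsion point. Multiplication by $2$ maps $X$ birationally onto a surface $X_2$. The map $\chi|_X$ is open, hence onto, and each of its level sets has real dimension $3$. The set $X_2\cap(t+T)$ is the union of the images of two such level sets. A leaf in $X_2$ is the image of a leaf in $X$, which stays in one level set. So its closure is strictly smaller than $X_2\cap(t+T)$.
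\end{sample}

In \cite{PS} the algebraic and the o-minimal theorems run in parallel. The last example shows that this is no longer so for flows on subvarieties.

\begin{sample}
Let $Y\sub\RR^3/\ZZ^3$ be the image of the real analytic surface $x_3=\sin2\pi x_1$, and let $A$ be the plane $x_3=x_2$. The curve
\[U=\{(s,\sin2\pi s,\sin2\pi s):s\in\RR\}\]
is a component of the intersection of $A$ with the preimage of $Y$. Its affine hull is $A$, but it stays within bounded distance of a line. Hence Theorem~\ref{thm:intro1}(i) fails for real analytic subsets of real tori.
\end{sample}

\end{document}
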